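# The geography of complex hyperbolic disc bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every genus, we determine all pairs (Euler number $e$, Toledo invariant $\tau$) of convex cocompact complex hyperbolic disc bundles with $e/\chi<1/2$. In particular, the conjectured identity $2e+2\chi=-3|\tau|$ fails in every genus. We also construct bundles with $e/\chi>1/2$, and we replace the computer-found turnover families of Botós and Grossi by a theorem valid over every closed oriented hyperbolic 2-orbifold.

## 1. Introduction

Let $B$ be the complex hyperbolic plane and $G=\mathrm{PU}(2,1)$. A *complex hyperbolic disc bundle* is a manifold $M=B/\Gamma$, with $\Gamma\subset G$, that is diffeomorphic to an orientable open disc bundle over a closed oriented surface $\Sigma$ of genus $g\ge2$. We give $M$ its complex orientation and put
$$\chi=2-2g,\qquad e=\Sigma\cdot\Sigma,\qquad c=\langle c_1(M),[\Sigma]\rangle .$$
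The Toledo invariant is $\tau=\frac23c$ [GKL, §2.2]. One has $|c|\le 3g-3$ [To], and $c$ labels the components of the character variety [Xi]. Reversing the orientation of $\Sigma$ changes the sign of $c$ and preserves $e$. The $\mathbb R$-Fuchsian bundles have $e=-\chi$, and the $\mathbb C$-Fuchsian ones have $e=\chi/2$.

### Previous results

- Goldman, Kapovich and Leeb [GKL] realized every even integer $\tau$ with $|\tau|\le|\chi|$.
- Anan'in, Grossi and Gusevskii [AGG] found many examples with $0<e/\chi<1/2$, including examples with fractional $\tau$. They proposed the complex Gromov–Lawson–Thurston (GLT) conjecture: a disc bundle is complex hyperbolic if and only if $|e|\le|\chi|$.
- Trivial bundles were found in [AGu], [BG] and [BF].
- Botós and Grossi [BG] found by computer a finite list of two-dimensional families over turnovers $S^2(n_1,n_2,n_3)$, with $-1\le e/\chi<1/2$.
- Bronstein [Br] realized $\tau=2-2g+\frac23d$ for $g$ large compared with $d$. He left open whether every component contains a convex cocompact representation.

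With the Euler number in [GKL] corrected as in [Bo], all these examples satisfy
$$e+|c|=2g-2,\qquad\text{equivalently}\qquad 2e+2\chi=-3|\tau|. \tag{$\star$}$$
Botós [Bo] conjectured that $(\star)$ always holds. This would imply $e/\chi\le1/2$. I know of no earlier example violating either statement.

### Results

**Theorem A.** *Let $g\ge2$, and let $e,c$ be integers with $e>1-g$. There is a convex cocompact complex hyperbolic disc bundle with invariants $(g,e,c)$ if and only if*
$$e\equiv c\pmod 2\qquad\text{and}\qquad e+|c|\le 2g-2 .$$
*When it exists, it belongs to a $16(g-1)$-dimensional family of such structures.*

**Theorem B.** *There is $\varepsilon>0$ such that, for every $g\ge2$, every integer $e$ with*
$$-(1+\varepsilon)(g-1)\le e\le 2g-2$$
*is the Euler number of a convex cocompact complex hyperbolic disc bundle of genus $g$. In particular, $e/\chi>1/2$ occurs in every sufficiently large genus.*

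On an orbifold, the divisor $D=\sum m_x\,x$ has degree $\sum m_x/n_x$, where $n_x$ is the order of the point $x$.

**Theorem C.** *Let $\mathcal O$ be a closed hyperbolic orbifold Riemann surface, and let $D\ge0$ be a divisor with $\deg D<\frac32|\chi(\mathcal O)|$. Then the disc orbibundle of $K_{\mathcal O}(-D)$ carries a convex cocompact complex hyperbolic structure whose fibres are complex geodesics. It has $e=|\chi|-\deg D$ and $c=-\deg D$.*

*In particular, let $0\le k_j\le n_j-3$ be any integers with $\sum_{j=1}^3 k_j/n_j<\frac32\big(1-\sum 1/n_j\big)$. Then there is a two-dimensional family of such structures over $S^2(n_1,n_2,n_3)$ with $e=1-\sum(k_j+1)/n_j$.*

The last inequality says exactly that $e/\chi<1/2$. It therefore holds for every parameter list among the non-rigid examples of [BG].

**Corollary.** *In every genus $g\ge2$:*

1. *The conjecture $(\star)$ is false. For example, $\Sigma\times\mathbb R^2$ has a complex hyperbolic structure with $\tau=0$.*
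2. *Every component of the character variety contains a convex cocompact representation.*

For (1), take $e=c=0$ in Theorem A. For (2), take $e=2g-2-|c|$ if $|c|<3g-3$, and a $\mathbb C$-Fuchsian group otherwise.

The main new results are Theorem B and the existence, in Theorem A, of all the bundles violating $(\star)$. The necessity in Theorem A is a short application of the known adjunction inequality. The complex GLT conjecture is not settled here, and $\varepsilon$ is not made explicit.

### Sources of the method

Fibrations by complex geodesics appear in [AGG], and gluing along short geodesics in [GKL]. The Hodge bundles of §3 appear in [LM]. Deducing geometric structures or discreteness from a nowhere-vanishing component of a Higgs field follows [CTT], [Fi], [BD] and [LZ]. I have not been able to compare Theorem C with the very recent [BDL], and Theorem C and Corollary (2) may overlap with that work.

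A bundle fibred by complex geodesics as in Theorem C satisfies $(\star)$. To escape $(\star)$, we join two such fibrations by a *folded neck*, across which the complex orientation of the fibres is reversed.

## 2. Compact structures and transverse families

Let $V=\mathbb C^3$ have coordinates $(w,z,u)$ and Hermitian form $|z|^2-\operatorname{Im}(w\bar u)$. In the chart $u=1$,
$$B=\{(z,w):\operatorname{Im}w>|z|^2\}.$$
Its closure $\bar B\subset\mathbb P(V)$ has a single point $\infty$ outside this chart.

A *$\bar B$-structure* on a 4-manifold with boundary is an immersion $\mathrm{dev}$ of its universal cover into $\bar B$, equivariant under a holonomy representation $\rho$ into $G$, such that $\mathrm{dev}^{-1}(\partial B)$ is the boundary.

**Lemma 1.** *Let $\bar M$ be a compact connected manifold with a $\bar B$-structure, and let $M$ be its interior. Then $\rho$ is faithful and convex cocompact, and $M\cong B/\rho(\pi_1M)$. Every representation near $\rho$ is also the holonomy of a $\bar B$-structure on $\bar M$.*

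*Proof.* Suppose $x_i\in M$ converges to $x\in\partial\bar M$. In a chart at $x$, the closed hyperbolic unit balls about the $x_i$ shrink to $x$. So no point of $M$ lies within distance $1$ of infinitely many $x_i$, and the sequence is not Cauchy. Since $\bar M$ is compact, $M$ is complete. Hence $\mathrm{dev}$ maps $\tilde M$ diffeomorphically onto $B$.

An open map from a Hausdorff space is injective if it is injective over a dense subset of its target. So $\mathrm{dev}$ identifies the universal cover of $\bar M$ with an open set $B\cup\Omega\subset\bar B$, on which the action is properly discontinuous and cocompact. This set misses the limit set. The convex hull of the limit set is therefore closed in $B\cup\Omega$, and has compact quotient.

The last claim is the Ehresmann–Thurston principle. The structure is a section of a flat $\bar B$-bundle, transverse to the horizontal foliation. A nearby representation is the holonomy of a nearby flat connection on the same $G$-bundle, and the same section remains transverse. ∎

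Let $\mathcal C$ be the manifold of *closed* complex geodesics, that is, of discs $\bar B\cap\mathbb P(F)$ with $F\subset V$ a plane of signature $(1,1)$. Let $S$ be an oriented surface, and let $f:\tilde S\to\mathcal C$ be smooth and equivariant under $\rho:\pi_1S\to G$. Then
$$M_f=\{(s,x):x\in f(s)\}/\pi_1S$$
is a closed disc bundle over $S$, oriented by $S$ and the complex orientation of the fibres.

We call $f$ *transverse* if $(s,x)\mapsto x$ is an orientation-preserving immersion. Since the discs are compact, this is an open condition on the 1-jet of $f$. If $S$ is closed, a transverse $f$ gives a $\bar B$-structure on $M_f$.

Choose an equivariant section $x(s)\in f(s)\cap B$, and let $\nu=T_xf$ be the vertical tangent line bundle along it. Transversality gives an isomorphism of oriented plane bundles
$$TS\cong T_xB/\nu. \tag{1}$$
For the flag $x\subset F\subset V$ we have $\nu=\operatorname{Hom}(x,F/x)$ and $T_xB/\nu=\operatorname{Hom}(x,V/F)$. Hence
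$$\det T_xB=\nu\otimes(T_xB/\nu),\qquad Q:=\nu\otimes(T_xB/\nu)^{-2}=(V/F)^{-3}\otimes\det V. \tag{2}$$
These identifications are $G$-equivariant, and $Q$ depends only on $F$. For closed $S$, (1) and (2) give $c=\chi+e$.

**Remark 2.** A complex hyperbolic disc bundle with $e\ne\chi/2$ has irreducible holonomy. Indeed, a reducible non-elementary group preserves a complex geodesic. The quotient of that geodesic would be a closed surface of self-intersection $\chi/2$ onto which $M$ deformation retracts.

## 3. Hodge bundles and the proof of Theorem C

Let $\bar R$ be a compact Riemann surface, $Z\subset\bar R$ a finite set, possibly empty, and $R=\bar R\setminus Z$. Put $K=K_{\bar R}(Z)$, and assume $k=\deg K=-\chi(R)>0$. Let $D\ge0$ be a divisor of degree $d<\frac32k$. Define
$$E=L_1\oplus L_2\oplus L_3=K(-D)\oplus\mathcal O_{\bar R}\oplus K^{-1}.$$
The Higgs field $\theta$ has two components: the inclusion $\theta_1:L_1\to L_2\otimes K$ and the isomorphism $\theta_2:L_2\to L_3\otimes K$.

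Since $\theta$ is generically regular nilpotent, the only proper nonzero invariant subbundles are $L_3$ and $L_2\oplus L_3$. Their slopes $-k$ and $-k/2$ are less than the slope $-d/3$ of $E$. Thus $(E,\theta)$ is stable.

We use the following known results.

**(H1)** [S1, Theorem 1 and §8]. If $Z=\emptyset$, there is a Hermitian–Einstein metric $h$ for $(E,\theta)$ with respect to the hyperbolic area form, unique up to a constant. It is an orthogonal sum $h_1\oplus h_2\oplus h_3$, and $\nabla=\nabla_h+\theta+\theta^*$ is projectively flat.

**(H2)** [S2, main theorem, table of residues, and Theorem 8]. If $Z\neq\emptyset$, give $E$ a single real parabolic weight $\alpha_x$ at each $x\in Z$, chosen so that the parabolic degree is zero. Then there is a metric $h=h_1\oplus h_2\oplus h_3$ over $R$ for which $\nabla$ is flat, and:

- in a local coordinate $\xi$ at $x\in Z$, a local generator of any $L_i$ has norm $|\xi|^{\alpha_x+o(1)}$;
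- the monodromy at $x$ is a scalar times a unipotent element whose logarithm has the Jordan type of $\operatorname{Res}_x\theta$;
- the monodromy representation is irreducible. (The residues are nilpotent, so the corresponding stable filtered local system has trivial filtration.)

In both cases $\nabla$ preserves the form $h_1-h_2+h_3$. We obtain a representation $\rho:\pi_1R\to G$ and an equivariant holomorphic period map $\Phi=(L_1\subset F)$ on $\tilde R$, where $F=L_1\oplus L_2$.

**(H3)** The nilpotent orbit theorem ([Sch, 4.9]; [SS] for complex variations). Near a puncture write $\xi=\exp(2\pi i\zeta)$, and suppose $\Phi(\zeta+1)=\exp(N')\Phi(\zeta)$ with $N'$ nilpotent. Then $\exp(-\zeta N')\Phi(\zeta)$ extends holomorphically over $\xi=0$ as a map to the flag manifold. If $\Phi_\infty$ is its value there, then $\exp(\zeta N')\Phi_\infty$ lies in the period domain for large $\operatorname{Im}\zeta$.

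**Lemma 3.** *The family $f=\bar B\cap\mathbb P(F)$ is transverse, and $M_f$ is the closed unit disc bundle of $\operatorname{Hom}(L_2,L_1)=K(-D)$.*

*Proof.* The disc $f(s)$ consists of the lines spanned by vectors $v=v_1+v_2$ with $v_i\in L_i$, $v_2\ne0$ and $|v_1|\le|v_2|$. This proves the second claim.

For a local section $v$ of this form, $\nabla v\equiv\theta_2(v_2)$ modulo $F$. Since $\theta_2$ and $v_2$ do not vanish, the induced map $T_sR\to\operatorname{Hom}(\mathbb Cv,V/F)$ is a complex linear isomorphism. Its target is the normal space to $f(s)$ at $[v]$, so $f$ is transverse. ∎

**Proof of Theorem C.** Choose a finite Galois cover $R\to\mathcal O$ by a closed surface, and apply the construction to the pullback of $D$. The deck group acts on $(E,\theta)$ and preserves $h$ by uniqueness. So $\rho$ extends to the orbifold group, and $f$ is equivariant for the extension. Lemmas 1 and 3 identify $B$ equivariantly with the open disc bundle of $K(-D)$ over $\tilde R$. Thus $e=|\chi|-\deg D$ and $c=\chi+e=-\deg D$.

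For a turnover with cone points $x_j$, take $D=\sum k_jx_j$. The generator that rotates the base by $\omega=\exp(2\pi i/n_j)$ rotates the fibre by $\omega^{-k_j-1}$. Its eigenvalues are thus proportional to $1,\omega,\omega^{-k_j-1}$. These are distinct, so its conjugacy class has dimension $6$.

The representation is irreducible by Remark 2. By Weil's formula [We], the character variety has dimension $3\cdot6-2\cdot8=2$ near it. A nearby representation sends each generator to a nearby conjugate. Move $f$ by these conjugations near the cone points and interpolate over the rest of a fundamental polygon. The result is equivariant and $C^1$-close to $f$ on the polygon, hence transverse. ∎

## 4. Blocks

Define $N,H,J\in\mathfrak g=\mathfrak{su}(2,1)$ by their flows:
$$\exp(tN)(z,w)=(z,w-t),\quad \exp(tH)(z,w)=(\mathrm e^{t/2}z,\mathrm e^tw),\quad \exp(tJ)(z,w)=(\mathrm e^{2\pi it}z,w).$$
The element $J$ commutes with $N$ and $H$. Put
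$$X(\ell,\phi)=N+\ell H+\phi J.$$
For real $a$, the Heisenberg translation $U_a(z,w)=(z+a,\,w+2iaz+ia^2)$ commutes with $N$. For a parameter $y\ge1$, put
$$C_0=\bar B\cap\{w=iy\},\qquad C_a=U_aC_0=\{w=2iaz-ia^2+iy,\ |z-a|^2\le y\}.$$

**Definition.** A *block* is a transverse family $(S,\rho,f)$ over a compact connected oriented surface with nonempty boundary, with the following boundary data. Each boundary component has a lift to $\tilde S$, parametrized by $t\in\mathbb R$ in the boundary orientation, with deck transformation $\gamma:t\mapsto t+1$, on which
$$f(t)=\exp(tX)\,C,\qquad\rho(\gamma)=\exp X$$
for some $X\in\mathfrak g$ and $C\in\mathcal C$. The $G$-conjugacy class of $(X,C)$ is the *type* of the component.

For instance, $(N,C_0)$ and $(N,C_a)$ are the same type.

On the boundary of a block, take the section $x(t)=\exp(tX)x_0$ and trivialize the line bundles of §2 by the flow. Let $e(S)\in\mathbb Z$ be the degree of $\nu$ relative to this trivialization. It does not depend on $x_0$.

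Under (1), the trivialization of $T_xB/\nu$ is the tangent field of $\partial S$, so this bundle has relative degree $\chi(S)$. By (2), the relative degrees satisfy
$$\deg(\det T_xB)=\chi(S)+e(S),\qquad \deg Q=e(S)-2\chi(S). \tag{3}$$

**Lemma 4 (Fuchsian blocks).** *Let $S$ have $n\ge1$ boundary components and $\chi(S)<0$. Let $\sigma=\pm1$, $0<\ell\le1$ and $\psi\in\mathbb R$, and suppose $\chi(S)/2+\sigma n\psi\in\mathbb Z$. Then $S$ carries a block whose boundary components all have type $(\sigma X(\ell,\psi),C_0)$, and*
$$e(S)=\chi(S)/2+\sigma n\psi .$$
*For $\sigma=1$, the value $\ell=0$ is also allowed.*

*Proof.* In the upper half-plane $\{z=0\}$ with curvature $-1$, consider the orbit of $iy$ under $N+\ell H$. It stays at distance $\operatorname{arsinh}(1/\ell y)$ from the axis $\operatorname{Re}w=1/\ell$, which lies to its right.

Take a complete hyperbolic surface homeomorphic to the interior of $S$, with $n$ funnels whose core geodesics have length $\ell$. Truncate each end at distance $\operatorname{arsinh}(1/\ell y)$ from its core geodesic. Cut inside the funnel if $\sigma=-1$, and on the other side if $\sigma=1$. The collar lemma permits the latter, since $\ell y>\sinh(\ell/2)$. If $\ell=0$, use cusps and cut along horocycles of length $1/y$. Each boundary component is now modelled on the orbit of $iy$ under $\sigma(N+\ell H)$.

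The stabilizer $G_0$ of $\{z=0\}$ consists of the maps
$$(z,w)\mapsto\Big(\frac{\lambda z}{\gamma w+\delta},\frac{\alpha w+\beta}{\gamma w+\delta}\Big),\qquad |\lambda|=1,\quad\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}\in \mathrm{SL}_2(\mathbb R).$$
It is a central extension of $\mathrm{PSL}_2(\mathbb R)$ by $\exp(\mathbb RJ)$. Since $\pi_1S$ is free, we can lift the holonomy to $G_0$. Let $f(s)$ be the disc $\{w=w(s)\}$, where $w(s)$ is the developing map. This is a block with types $(\sigma X(\ell,\psi_j),C_0)$ for some real numbers $\psi_j$.

Along $\{z=0\}$, the group $G_0$ multiplies $\partial_z^{\otimes2}\otimes dw$ by $\lambda^2$. So $\nu^2\otimes TS^{-1}$ is a flat unitary line bundle. On the $j$-th boundary component, its flow trivialization turns through the angle $4\pi\sigma\psi_j$ relative to a parallel one. By Stokes' theorem,
$$2e(S)-\chi(S)=2\sigma\sum_j\psi_j .$$
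Since $e(S)$ is an integer, the hypothesis gives $\sum\psi_j\equiv n\psi \pmod 1$. We may therefore multiply the lift by a character $\pi_1S\to\exp(\mathbb RJ)$ so that every $\psi_j$ can be taken equal to $\psi$. The same formula then gives $e(S)$. ∎

**Lemma 5 (Hodge blocks).** *Let $S$ have $n\ge1$ boundary components and $\chi(S)=-k$. Let $d$ be an integer with $n\le d<\frac32k$. For all large $y$, the surface $S$ carries a block with irreducible holonomy, all boundary types $(N,C_0)$, and $e(S)=k-d$.*

*Proof.* Apply §3 with $R$ homeomorphic to the interior of $S$ and with $D\ge Z$ of degree $d$. At a puncture $\theta_1$ vanishes, so $\operatorname{Res}\theta$ has rank one. A rank-one nilpotent element of $\mathfrak g$ is conjugate to $\pm N$. By (H2), we may assume that the local monodromy is $w\mapsto w\pm1$. Let $F_\infty$ be the plane of the flag $\Phi_\infty$ in (H3).

*Step 1: the line $\mathbb P(F_\infty)$ does not contain $\infty$.* Otherwise $F_\infty$ contains the image of $N$, so it is $N$-invariant. By (H3), it then has signature $(1,1)$. Moreover $F(\zeta)\to F_\infty$ with derivative $O(|\zeta\xi|)$ in the strip $0\le\operatorname{Re}\zeta\le1$.

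This derivative is $\theta_2(\partial_\zeta)\in\operatorname{Hom}(L_2,L_3)\subset\operatorname{Hom}(F,V/F)$. Up to sign, its squared $h$-norm is the value of the $G$-invariant Hermitian form on $T\mathcal C=\operatorname{Hom}(F,V/F)$. That form is bounded near $F_\infty$, so the norm is $O(|\zeta\xi|)$. But $\theta_2(\partial_\zeta)$ is a local generator of $\operatorname{Hom}(L_2,L_3)$ at the puncture, so its norm is $|\xi|^{o(1)}$ by (H2). This is a contradiction.

*Step 2: normalization and truncation.* By Step 1 and (H3),
$$\mathbb P(F(\zeta))=\{w=\pm\zeta+\alpha(\xi)z+\beta(\xi)\},$$
with $\alpha,\beta$ holomorphic at $0$. These lines meet $B$, so the sign is $+$. After applying a Heisenberg translation and translating $\zeta$, we may assume $\alpha(0)=\beta(0)=0$.

Multiply $\alpha$ and $\beta$ by $\kappa(\operatorname{Im}\zeta-y)$, where $\kappa$ is a fixed smooth function equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. On the discs with $y-2\le\operatorname{Im}\zeta\le y$ we have $|z|=O(\sqrt y)$. So the differential of $w$ at fixed $z$ is $d\zeta+O(\sqrt y\,\mathrm e^{-2\pi y})$, and the modified family is transverse for large $y$.

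Truncate at $\operatorname{Im}\zeta=y$. The boundary is $\zeta=iy-t$, and it has type $(N,C_0)$.

*Step 3: the Euler number.* Before the modification, $Q=L_1L_2L_3^{-2}$, which has degree $3k-d$ on $\bar R$. The linear form $\lambda_\zeta=w-\alpha z-(\zeta+\beta)u$ has kernel $F(\zeta)$. By (2), $\lambda_\zeta^3$ tensored with a fixed generator of $\det V$ is a single-valued holomorphic section of $Q$ near the puncture.

The squared norm of $\lambda_\zeta$ is a constant multiple of $\operatorname{Im}(\zeta+\beta)+|\alpha|^2/4$. So the section has norm $|\xi|^{o(1)}$, as does a local generator of $L_1L_2L_3^{-2}$. Their ratio therefore extends holomorphically, without a zero, across the puncture.

The cut-off deforms this section through nonvanishing sections to the one defined by $(w-\zeta u)^3$, which is the flow trivialization. Hence the relative degree of $Q$ is $3k-d$. By (3), $e(S)=k-d$. ∎

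Next we deform the boundary types. Let $(S,\rho,f)$ be a block with types $(N,C^{(j)})$. Choose $A_j\in G$ such that $A_jf(t)=\exp(tN)C^{(j)}$ on the $j$-th boundary lift and $A_j\rho(\gamma_j)A_j^{-1}=\exp N$. Since $\pi_1S$ is free, $\operatorname{Hom}(\pi_1S,G)$ is a manifold. Define
$$\Psi:\operatorname{Hom}(\pi_1S,G)\times G^n\to G^n,\qquad\Psi_j(\rho',A')=A_j'\rho'(\gamma_j)A_j'^{-1}.$$
Let $\mathfrak z\subset\mathfrak g$ be the centralizer of $\rho$. Since $N$ is nilpotent, $\exp$ has a local inverse $\log$ taking $\exp N$ to $N$.

**Lemma 6.**

*(a) The right-trivialized image of $d\Psi$ at $(\rho,A)$ is*
$$\Big\{(v_j)\in\mathfrak g^n:\ \sum_j\operatorname{tr}\big(v_j\operatorname{Ad}(A_j)\eta\big)=0\ \text{ for all }\eta\in\mathfrak z\Big\}.$$
*In particular, $\Psi$ is a submersion there if $\rho$ is irreducible.*

*(b) For every $(\rho',A')$ near $(\rho,A)$, the surface $S$ carries a block with types $(\log\Psi_j(\rho',A'),C^{(j)})$ and the same $e(S)$.*

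*Proof.* (a) Apply $\operatorname{Ad}(A_j)^{-1}$ to the $j$-th coordinate. The image then consists of the tuples
$$\big(b(\gamma_j)+(1-\operatorname{Ad}\rho(\gamma_j))\eta_j\big)_j,$$
where $b$ is a cocycle and $\eta_j\in\mathfrak g$. So it is the preimage in $\mathfrak g^n$ of the image of
$$H^1(S;\mathfrak g)\to H^1(\partial S;\mathfrak g)=\bigoplus_j\mathfrak g/(1-\operatorname{Ad}\rho(\gamma_j))\mathfrak g .$$
The latter image is the kernel of $H^1(\partial S;\mathfrak g)\to H^2(S,\partial S;\mathfrak g)$. By Poincaré–Lefschetz duality for the trace form, this map is dual to the restriction $\mathfrak z=H^0(S;\mathfrak g)\to H^0(\partial S;\mathfrak g)$. This gives (a).

(b) The flat $\mathcal C$-bundles over $S$ form a smooth family parametrized by $(\rho',A')$. Over $\partial S$ they have the smooth family of sections $t\mapsto A_j'^{-1}\exp(t\log\Psi_j)C^{(j)}$, which agrees with $f$ at $(\rho,A)$. Extend it to a smooth family of sections over $S$ through $f$. Since $S$ is compact, nearby members are transverse. The integer $e(S)$ is constant in the family. ∎

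## 5. Gluing

Over a boundary component of type $(X,C)$, the bundle $M_f$ restricts to a *wall* $C\times\mathbb R/\mathbb Z$, developed by $(x,t)\mapsto\exp(tX)x$. The isomorphism (1) preserves orientation and sends $\partial_t$ to $X$. Consequently:

> A block lies on the side of its wall to which the vector field $iX$ points.

Components of types $(X,C)$ and $(-X,C)$ therefore have the same wall and lie on opposite sides of it. They can be glued directly. The next lemma joins components with the *same* $X$.

**Lemma 7 (folded neck).** *Fix $y$ and real numbers $a,a'$ with $|a-a'|>2\sqrt y$. There is $\delta>0$ such that the following holds for $X=X(\ell,\phi)$ whenever $0<\ell<\delta$ and $|\phi|<\delta$. There is an embedding $\iota:\bar D^2\times[0,1]\times\mathbb R\to\bar B$ such that:*

- *$\iota(x,s,t)=\exp(tX)\,\iota(x,s,0)$;*
- *$\iota^{-1}(\partial B)=\partial\bar D^2\times[0,1]\times\mathbb R$;*
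- *$\iota(\bar D^2,0,0)=C_a$ and $\iota(\bar D^2,1,0)=C_{a'}$;*
- *$iX$ points out of the image along both walls $s=0$ and $s=1$.*

*Proof.* The vector field $X$ is
$$\dot z=(\ell/2+2\pi i\phi)z,\qquad\dot w=\ell w-1 .$$
For $\ell>0$, let $Y=\bar B\setminus\{(0,1/\ell),\infty\}$. The function $|w-1/\ell|$ is positive on $Y$, and the flow multiplies it by $\mathrm e^{\ell t}$. So $Y$ is a principal $\mathbb R$-bundle over its orbit space
$$\Delta\cong\{|w-1/\ell|=1\}\cap\bar B\cong\{(z,\vartheta):0\le\vartheta\le\pi,\ |z|^2\le\sin\vartheta\}.$$
This is a smooth compact convex body, hence a closed 3-ball.

The solid paraboloid $\Pi=\{\operatorname{Re}w=0,\ \operatorname{Im}w\ge|z|^2\}$ is transverse to the flow and meets each orbit at most once. It is thus identified with an open subset of $\Delta$.

A point $(z,w)$ with $\ell\operatorname{Re}w<1$ reaches $\Pi$ at time $-\ell^{-1}\log(1-\ell\operatorname{Re}w)$. On a fixed compact neighbourhood of $C_a\cup C_{a'}$, the projection to $\Pi$ therefore depends smoothly on $(\ell,\phi)$ near $(0,0)$, including at $\ell=0$.

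At $(\ell,\phi)=(0,0)$, the projection forgets $\operatorname{Re}w$. It embeds $C_a$ as the plane section
$$\Pi\cap\{\operatorname{Im}w=2a\operatorname{Re}z-a^2+y\}.$$
This disc cuts off a compact cap of $\Pi$ lying over $\{|z-a|^2\le y\}$. The vector $iN$ decreases $\operatorname{Im}w$, so it points into the cap. The same holds for $a'$. The two caps are disjoint because $|a-a'|>2\sqrt y$.

By isotopy extension, these properties persist for small $(\ell,\phi)$. The discs $C_a$ and $C_{a'}$ project to neatly embedded discs that cut off disjoint compact caps, and $iX$ points into the caps.

For $\ell>0$, let $W$ be the closure of the complement of the two caps in the ball $\Delta$. By Alexander's theorem, $W\cong\bar D^2\times[0,1]$, with the two discs as its ends. The discs $C_a$ and $C_{a'}$ are sections of $Y\to\Delta$ over these ends. Extend them to a section over $W$, and apply the flow to obtain $\iota$. ∎

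**Proposition 8.** *Take finitely many blocks $S_i$ with signs $s_i=\pm1$. Pair off their boundary components so that each pair is of one of two kinds:*

- ***straight:** the types are $(X,C)$ and $(-X,C)$, and the blocks have equal signs;*
- ***folded:** the types are $(X,C_a)$ and $(X,C_{a'})$ as in Lemma 7, and the blocks have opposite signs.*

*If the resulting closed surface is connected and has negative Euler characteristic, there is a convex cocompact complex hyperbolic disc bundle with*
$$\chi=\sum\chi(S_i),\qquad e=\sum e(S_i),\qquad c=\sum s_i\big(\chi(S_i)+e(S_i)\big).$$

*Proof.* At a straight pair, identify the two walls. At a folded pair, insert the neck $\bar D^2\times[0,1]\times\mathbb R/\mathbb Z$, developed by $\iota$.

Along every wall, the two adjacent pieces lie on opposite sides. Their developing maps therefore combine to give charts onto open subsets of $\bar B$. We obtain a compact manifold $\bar M$ with a $\bar B$-structure, and Lemma 1 applies.

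Each piece is a smooth disc bundle, and the gluing maps preserve fibres. By uniqueness of smooth gluing, $\bar M$ is diffeomorphic to a smooth disc bundle over the glued surface $\Sigma$. This bundle is linear by Smale's theorem $\operatorname{Diff}(\bar D^2)\simeq \mathrm O(2)$.

The boundary parameters are opposite at a straight pair and equal at a folded pair. Hence the orientations $s_i[S_i]$ fit together to orient $\Sigma$. Together with the complex orientation of $\bar M$, this orients the fibres. Over a negative block, both the base and the fibre orientations are reversed.

Choose a section, a vertical vector field along it, and a section of $\det TM$ along it. Take all three to be flow-invariant on the walls and necks, and the last two to be nonzero there. This is possible because the base of a neck, modulo the flow, is an interval. All zeros then lie in the blocks.

The index of a zero of the vertical field is unchanged when both base and fibre are reversed. So $S_i$ contributes $e(S_i)$ to $e$. The orientation of $\det TM$ is always the complex one. So by (3), $S_i$ contributes $s_i(\chi(S_i)+e(S_i))$ to $c$. ∎

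## 6. Proof of Theorem A

**Necessity.** The congruence $e\equiv c\pmod2$ is Wu's formula.

If $M$ is convex cocompact, it is the interior of a compact complex surface with strictly pseudoconvex boundary. Removing a thin collar leaves a compact Kähler domain with strictly pseudoconvex boundary that contains the zero section. This domain is a weak symplectic filling of its boundary. It therefore embeds symplectically in a closed symplectic 4-manifold [El, Et], which may be taken to have $b^+>1$ (see [KM]).

In such a manifold, every embedded closed connected oriented surface of genus $g\ge1$ satisfies the adjunction inequality
$$\Sigma\cdot\Sigma+|\langle c_1,[\Sigma]\rangle|\le2g-2$$
(see [Ta] and [OS]; the latter covers negative self-intersection). Thus $e+|c|\le 2g-2$.

**Existence.** After reversing the orientation of $\Sigma$ if necessary, assume $c\ge0$. Put
$$p=\tfrac12(2g-2-e-c),\qquad q=\tfrac12(2g-2-e+c).$$
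These are integers with $0\le p\le q$ and $p+q\le3g-4$. If $p=0$, apply Theorem C with $\deg D=q$ and reverse the orientation of $\Sigma$.

Suppose $p\ge1$. Put $k_+=\lceil2p/3\rceil$ and $k_-=2g-2-k_+$. Then $p\le\frac32k_+\le p+1$, and so
$$\tfrac32k_-\ge3g-4-p\ge q .$$
Write $d_+=p$ and $d_-=q$. We have $d_\pm\le\frac32k_\pm$. Equality holds for at most one sign, because $p+q<3g-3$.

Let $n=1$ if $k_+$ is odd and $n=2$ if it is even. In the second case $p\ge2$, so always $n\le d_\pm$. Let $S_\pm$ be the surface with $n$ boundary components and Euler characteristic $-k_\pm$.

Fix $y$ large. Assign the values $0$ and $3\sqrt y$ to $a_+$ and $a_-$ in some order, giving $0$ to a side on which equality holds. We claim that, for all small $\ell>0$, the surface $S_\pm$ carries a block with all types $(X(\ell,0),C_{a_\pm})$ and with $e(S_\pm)=k_\pm-d_\pm$.

- If $d_\pm=\frac32k_\pm$, then $k_\pm$ is even. Use Lemma 4 with $\sigma=1$ and $\psi=0$. It gives $e(S_\pm)=-k_\pm/2=k_\pm-d_\pm$.
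- If $d_\pm<\frac32k_\pm$, take the block of Lemma 5 and write its types as $(N,C_{a_\pm})$. Its holonomy is irreducible, so Lemma 6 allows us to replace $N$ by $X(\ell,0)$.

Give $S_\pm$ the sign $\pm$, and join the two blocks by $n$ folded necks. Proposition 8 gives a bundle of genus $g$ with Euler number $2g-2-p-q=e$ and Chern number $q-p=c$.

Finally, the holonomy is irreducible by Remark 2. The character variety therefore has dimension $(2g-2)\dim G=16(g-1)$ near it [We]. By Lemma 1, every nearby representation uniformizes the same bundle. ∎

## 7. Proof of Theorem B

By Lemma 4, twisting the boundary of a Fuchsian block changes its Euler number. When Fuchsian blocks are joined straight, these changes cancel. We use folded necks to make them add.

Take $y=1$. Let $\delta$ be given by Lemma 7 for $a=2$ and $a'=-2$.

**Step 1: a connecting block.** Let $T$ be a torus with two boundary components. Give it the block structure of Lemma 4 with $\sigma=1$ and $\ell=\psi=0$. Then $\chi(T)=-2$ and $e(T)=-1$.

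The holonomy $\rho$ lies in $G_0$ and projects to a lattice in $\mathrm{PSL}_2(\mathbb R)$. So $V$ splits into irreducible summands of dimensions $2$ and $1$, and the centralizer is $\mathfrak z=\mathbb RJ$.

Write the two types as $(N,C_2)$ and $(N,C_0)$, using conjugators $A_1\in U_2G_0$ and $A_2\in G_0$. By Lemma 6(a), the image of $d\Psi$ is the hyperplane
$$\operatorname{tr}(v_1\,U_2JU_2^{-1})+\operatorname{tr}(v_2J)=0 .$$
In the coordinates $(w,z,u)$, the matrix $J$ is diagonal and $U_2$ is unipotent upper triangular. Hence
$$\operatorname{tr}(J\,U_2JU_2^{-1})=\operatorname{tr}(J^2)\ne0 .$$
So $(J,0)$ is transverse to this hyperplane. It is the derivative of $(\exp X(0,\phi),\exp N)$ at $\phi=0$.

By the implicit function theorem, for every small $(\ell,\psi)$ the equation
$$\Psi(\rho',A')=\big(\exp X(\ell,\phi),\ \exp X(\ell,\psi)\big)$$
has a solution $(\rho',A',\phi)$, tending to $(\rho,A,0)$ as $(\ell,\psi)\to0$.

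Fix $\psi=1/(2n_0)$ with $n_0\ge3$ a large odd integer, and fix a small $\ell>0$. Choose them so that Lemma 6(b) applies, $\ell<\min(1,\delta)$, and $|\phi|<\delta$. We obtain a block, still denoted $T$, with $e(T)=-1=\chi(T)/2$ and types
$$(X(\ell,\phi),C_2),\qquad(X(\ell,\psi),C_0).$$
The isometry $(z,w)\mapsto(-z,w)$ commutes with $X(\ell,\phi)$ and takes $C_2$ to $C_{-2}$. So the first type is also $(X(\ell,\phi),C_{-2})$. Thus the first boundary components of two copies of $T$ form a folded pair.

**Step 2: assembly.** Let $m\ge1$, put $n=mn_0$, and let $g\ge3n-1$. Let $P_+$ and $P_-$ be surfaces with $n$ boundary components, of genus $0$ and $g-3n+1$ respectively.

Since $\chi(P_\pm)\equiv n\equiv m\pmod2$ and $n\psi=m/2$, Lemma 4 applies with $\sigma=-1$. It makes $P_\pm$ into blocks with all types $(-X(\ell,\psi),C_0)$ and
$$e(P_\pm)=\tfrac12\chi(P_\pm)-\tfrac m2 .$$

Give $P_\pm$ the sign $\pm$. To each boundary component of $P_\pm$, attach a copy of $T$ of the same sign along its second boundary component. These pairs are straight. Then pair the $n$ positive copies of $T$ with the $n$ negative copies along their first boundary components. These pairs are folded.

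Proposition 8 gives a convex cocompact complex hyperbolic disc bundle with
$$\chi=\chi(P_+)+\chi(P_-)-4n=2-2g,\qquad e=\tfrac12\chi-m=1-g-m .$$

**Step 3: conclusion.** Put $\varepsilon=1/(3n_0)$. If $1\le m\le\varepsilon(g-1)$, then $g\ge3mn_0+1$, so Step 2 realizes $e=1-g-m$. The value $e=1-g$ is realized by $\mathbb C$-Fuchsian groups. The values $1-g<e\le2g-2$ are realized by Theorem C. ∎
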